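\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\BBE}{\mathbb{E}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\blue}{\mathrm{blue}}

\title{A subquadratic exponent for Ramsey numbers\\ of degenerate graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that for $d\ge 2$, every $d$-degenerate graph $H$ on $n$ vertices has Ramsey number at most $2^{O(d^{4/3}\log^{5/3}d)}n$. The best previous bound was $2^{O(d^2)}n$, and the conjectured bound is $2^{O(d)}n$. We also prove the conjecture of Conlon, Fox, and Sudakov that $\log r(H)=\Theta(d+\log n)$ in the range $\log n\ge d\log^3 d$.
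\end{abstract}

\section{Introduction} \label{sec:intro}

Ramsey theory asks which patterns survive every partition of a large enough structure. For a graph $H$, the {\em Ramsey number} $r(H)$ is the least $N$ such that every red/blue coloring of the edges of $K_N$ contains a monochromatic copy of $H$. Ramsey \cite{Ramsey} showed that it is finite. Erd\H{o}s and Szekeres \cite{ErSz} proved that $r(K_t)\le 4^t$, and Erd\H{o}s \cite{Erdos} gave an exponential lower bound. We refer to \cite{survey} for an account of the subject.

Sparse graphs have much smaller Ramsey numbers. Call a graph {\em $d$-degenerate} if each of its nonempty subgraphs has minimum degree at most $d$. Burr and Erd\H{o}s \cite{BuEr} conjectured in 1973 that such graphs satisfy $r(H)\le c_d n$, where $n=|V(H)|$. For graphs of maximum degree $\Delta$, a linear bound was proved by Chv\'atal, R\"odl, Szemer\'edi, and Trotter \cite{CRST}. Graham, R\"odl, and Ruci\'nski \cite{GRR1,GRR2} placed the best constant between $2^{\Omega(\Delta)}$ and $2^{O(\Delta\log^2\Delta)}$, and Conlon, Fox, and Sudakov \cite{CFS} removed one logarithm. Dragani\'c and Sudakov \cite{DS} recently obtained the optimal bound $2^{O(\Delta)}$.

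For degenerate graphs, nearly linear bounds were found by Kostochka and Sudakov \cite{KoSu} and by Fox and Sudakov \cite{FS1,FS2}, and the conjecture was proved by Lee \cite{Lee}. He showed that if $H$ is $d$-degenerate and $q$-colorable, then $r(H)\le 2^{d2^{O(q)}}n$ provided that $n\ge 2^{d^22^{O(q)}}$, and he asked for the true growth of $c_d$. Sudakov \cite{Sudakov} had suggested that $c_d=2^{O(d)}$, which would match the lower bound. The best result so far is due to Chen and Lin \cite{CL}, who proved that $r(H)\le 2^{O(dq)}n$. Since one can always take $q=d+1$, this gives $c_d\le 2^{O(d^2)}$. The latter bound was also noted, for large $n$, by Dragani\'c and Sudakov \cite{DS}.

\medskip

Our main theorem replaces the factor $q$ in the exponent by its cube root, up to logarithms. As in \cite{Lee}, a graph is {\em universal} for a family if it contains every member of the family, and a color is universal if the graph formed by its edges is.

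\begin{thm} \label{thm:main}
There is a constant $C$ such that for all integers $d,q\ge2$ and $n\ge1$, if
\[
 N\ge 2^{Cd\,(q^{1/3}\log^{5/3}d\,+\,\log^3d)}\,n,
\]
then in every red/blue coloring of the edges of $K_N$, some color is universal for the $d$-degenerate $q$-colorable graphs with at most $n$ vertices.
\end{thm}

This improves on \cite{CL} as soon as $q$ is much larger than $\log^3 d$. Taking $q=d+1$ gives the following bound.

\begin{cor} \label{cor:main}
For $d\ge2$, every $d$-degenerate graph $H$ on $n$ vertices satisfies $r(H)\le 2^{O(d^{4/3}\log^{5/3}d)}n$.
\end{cor}

We do not prove the conjectured bound $2^{O(d)}n$, which remains open. A weaker conjecture of Conlon, Fox, and Sudakov \cite[Conjecture 2.16]{survey} states that $\log r(H)=\Theta(d+\log n)$ for every $n$-vertex graph $H$ of degeneracy $d$. It is known for graphs of bounded chromatic number (see \cite{survey}), and by \cite{CL} it holds when $\log n\ge d^2$. Part of our proof gives a second bound, which applies to this problem.

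\begin{thm} \label{thm:small}
There is a constant $C$ such that for $d\ge2$, every $d$-degenerate graph $H$ on $n$ vertices satisfies
\[
 \log r(H)\le \log n+C\Big(d\log^3d+\sqrt{d\log n}\,\log^{3/2}d\Big).
\]
In particular, $\log r(H)=\Theta(d+\log n)$ whenever $\log n\ge d\log^3d$.
\end{thm}

The proofs use several earlier ideas. The greedy embedding into sets that are dense everywhere is due to Graham, R\"odl, and Ruci\'nski \cite{GRR1}. Nested applications of dependent random choice appear in \cite{KoSu,FS2}. The random embedding controlled by moments of a defect function is due to Lee \cite{Lee}, and embedding by means of many cliques comes from \cite{DS,CL}. Apart from the bound $r(K_t)\le4^t$ and elementary probability, we prove everything that we use.

Section~\ref{sec:prelim} collects the tools and outlines the argument. Section~\ref{sec:embedding} describes a structure in the host graph that makes it universal. In Section~\ref{sec:main} we find this structure and prove both theorems, assuming one lemma whose proof is given in Section~\ref{sec:prepare}. Section~\ref{sec:remarks} contains some remarks.

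\medskip

\noindent\textbf{Notation}. Logarithms are to base $2$, and $[m]=\{1,\dots,m\}$. Tuples may have repeated entries. For a tuple $S$ of vertices of a graph, $\Gamma(S)$ is the set of vertices adjacent to all entries of $S$, and $\Gamma(S;X)=\Gamma(S)\cap X$. If $S$ is empty, then $\Gamma(S)$ is the whole vertex set. We write $e(X,Y)$ for the number of adjacent ordered pairs in $X\times Y$. In a coloring, $\Gamma_c$ and $e_c$ refer to the graph of color $c$. A $d$-degenerate graph on $p$ vertices has at most $dp$ edges, and it has a {\em degeneracy order}, in which each vertex has at most $d$ earlier neighbors.

\section{Preliminaries} \label{sec:prelim}

In proving the theorems we may assume that $d\ge2^{14}$, at the cost of changing $C$, and then that $q\le d+1$. Let $\mathcal H$ be the family of $d$-degenerate $q$-colorable graphs with at most $n$ vertices. Throughout the paper,
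\[
 D=4d,\quad k=4D,\quad w=2qk\le 64d^2,\quad h=\lceil5\log d\rceil,\quad \delta=2^{-h},\quad C_0=2\cdot10^{12}.
\]
We also fix an integer $E\ge C_0dh^3$, to be chosen later, and put $N=2^En$. The letter $G$ always denotes a graph on $N$ vertices, and all colorings are red/blue colorings of the edges of $K_N$. The {\em depth} of a set $X$ of host vertices is $\dep(X)=\log(N/|X|)$.

\subsection{Decomposing $H$}

Let $H\in\mathcal H$. Call $P\subseteq V(H)$ {\em closed} if every vertex outside $P$ has fewer than $2d$ neighbors in $P$. Intersections of closed sets are closed, so every set $B$ lies in a smallest closed set $\cl(B)$. It is obtained by repeatedly adding a vertex with at least $2d$ neighbors in the current set. If $x$ vertices are added, then counting edges gives $2dx\le d(|B|+x)$. Hence
\begin{equation} \label{eq:closure}
 |\cl(B)|\le2|B|.
\end{equation}

\begin{lem} \label{lem:split}
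Let $n=n_1\ge\dots\ge n_{J+1}>0$ be real numbers. There are closed sets $V(H)=U_1\supseteq\dots\supseteq U_{J+1}$ with $|U_i|\le n_i$ such that, for $i\in[J]$, every vertex of $U_i\setminus U_{i+1}$ has at most $8dn_i/n_{i+1}$ neighbors in $U_i$ and at most $8dn/n_{i+1}$ neighbors in $H$.
\end{lem}
\begin{proof}
Given $U_i$, let $B$ be the set of its vertices that violate one of the two degree bounds. Each bound is violated by at most $n_{i+1}/4$ vertices. Take $U_{i+1}=\cl(B)$. This set lies in the closed set $U_i$, and it has size at most $n_{i+1}$ by \eqref{eq:closure}.
\end{proof}

\subsection{Cliques and defect}

A set of vertices of $G$ has {\em clique depth at most $b$} if it contains at least $(2^{-b}N)^w$ ordered cliques on $w$ vertices. In a coloring, call a nonempty set $Z$ {\em lopsided} if $e_c(Z,Z)\le3\delta|Z|^2$ for some color $c$.

\begin{lem} \label{lem:cliques}
In every coloring the following hold.
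\begin{itemize}
\item[(i)] If $|Z|\ge4^w$, then $Z$ has clique depth at most $\dep(Z)+2w$ in some color.
\item[(ii)] If $Z$ is lopsided and $|Z|\ge1/\delta$, then $Z$ has clique depth at most $\dep(Z)+1$ in some color.
\end{itemize}
\end{lem}
\begin{proof}
(i) Any $4^w$ vertices contain a monochromatic $K_w$. By double counting, $Z$ contains at least $\binom{|Z|}{w}/\binom{4^w}{w}\ge(|Z|/4^w)^w$ of them. At least half have the same color, and each has $w!\ge2$ orderings.

(ii) Two independent uniform vertices of $Z$ fail to be joined in the majority color with probability at most $4\delta$. As $4\delta\binom w2\le\frac12$, at least half of the tuples in $Z^w$ are cliques in that color.
\end{proof}

Following Lee \cite{Lee}, for $m>0$ we define the {\em defect} $\omega(S;A)$ to be $0$ if $|\Gamma(S;A)|\ge m$, and $m/|\Gamma(S;A)|$ otherwise, where $m/0=\infty$. Given sets $A_1,\dots,A_q$, write $A_{-i}=\bigcup_{j\ne i}A_j$.

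\begin{dfn}
Vertex sets $A_1,\dots,A_q$ in $G$, not necessarily disjoint, form an {\em $(m,\eta)$-core} if
\[
 \sum_{i=1}^q\ \sum_{l=0}^D\ \sum_{S\in A_{-i}^l}(2/m)^l\,\omega(S;A_i)^{2D}\le\eta .
\]
\end{dfn}

The next lemma and its proof are a variant of \cite[Lemma 2.1]{CL}.

\begin{lem} \label{lem:core}
If $b\ge1$ and $Q$ has clique depth at most $b$, then $Q$ contains an $(m,\eta)$-core with $m=2^{-8b}N$ and $\eta=2^{-2bk}$.
\end{lem}
\begin{proof}
Let $\Omega_j$ be the set of ordered cliques on $jk$ vertices of $Q$. Since $|\Omega_{2q}|/|\Omega_q|\ge(2^{-2b}N)^{qk}$, there is a $j$ with $q<j\le2q$ and $|\Omega_j|\ge(2^{-2b}N)^k|\Omega_{j-1}|$. Choose a uniform member of $\Omega_j$ and cut it into blocks $K_1,\dots,K_j$ of length $k$. For $i\in[q]$, let $A_i$ be the common neighborhood in $Q$ of all blocks other than $K_i$. Then $K_i$ lies in $A_i$ and is joined to all of $A_{-i}$. Thus $K_i$ lies in $\Gamma(S;A_i)$ for every tuple $S$ from $A_{-i}$.

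Fix $i$ and $l$. We sum $\omega(S;A_i)^{2D}$ over all members of $\Omega_j$ and all $S\in A_{-i}^l$. There are at most $|\Omega_{j-1}|N^l$ choices for $S$ and the blocks other than $K_i$, and these choices determine $L=\Gamma(S;A_i)$. If $L$ is empty there is no choice for $K_i$, and if $|L|\ge m$ the defect is zero. Otherwise the choices of $K_i$ contribute at most $|L|^k(m/|L|)^{2D}\le m^k$. As $l\le k/4$, we get
\[
 \BBE\sum_{S\in A_{-i}^l}(2/m)^l\omega(S;A_i)^{2D}\le 2^{l}\,2^{2bk}(m/N)^{k-l}\le2^l\,2^{-4bk}.
\]
The sum over $i$ and $l$ is at most $q2^{D+1}2^{-4bk}\le\eta$, so some clique gives a core.
\end{proof}

\subsection{Rich sets}

\begin{dfn}
A nonempty set $V$ of vertices of $G$ is {\em $(\alpha,\varepsilon)$-rich} if, for every $X\subseteq V$ with $|X|\ge\alpha|V|$, fewer than $\varepsilon|V|$ vertices of $V$ have fewer than $\delta|X|$ neighbors in $X$.
\end{dfn}

Increasing $\alpha$ or $\varepsilon$ preserves this property. The halving argument in the next proof is that of Graham, R\"odl, and Ruci\'nski \cite{GRR1}.

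\begin{lem} \label{lem:rich}
Let $c$ be a color, $0<\varepsilon<1$, and $z$ a positive integer. If $|R|\ge2(4/\varepsilon)^hz$, then one of the following holds.
\begin{itemize}
\item[(i)] $R$ contains a lopsided set of size at least $z$.
\item[(ii)] There are $V\subseteq R_0\subseteq R$ such that $|V|\ge z$, $|R_0|\ge|R|/2$, the set $V$ is $(\varepsilon,\varepsilon)$-rich in color $c$, and $e_c(V,R_0)\ge\delta|V||R_0|$.
\end{itemize}
\end{lem}
\begin{proof}
We work in color $c$. Take a maximal family of disjoint $(\varepsilon,\varepsilon)$-rich subsets of $R$, each of size at least $z$, and let $R_0$ be its union. If $|R_0|\ge|R|/2$, then either $R_0$ is lopsided, or $e(R_0,R_0)\ge\delta|R_0|^2$ and some member $V$ of the family satisfies (ii).

Suppose that $|R_0|<|R|/2$. We show by induction on $j\ge0$ that every $U\subseteq R\setminus R_0$ with $|U|\ge(4/\varepsilon)^jz$ contains a set $Z$ with $|Z|=2^jz$ and $e(Z,Z)\le(2^{-j}+2\delta)|Z|^2$. The case $j=h$ gives (i), and the case $j=0$ is trivial.

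Let $j\ge1$. Since $U$ is not rich, it has subsets $X,Y$ of size at least $\varepsilon|U|\ge4(4/\varepsilon)^{j-1}z$ such that each vertex of $Y$ has fewer than $\delta|X|$ neighbors in $X$. Find $Z_1\subseteq Y$ by induction. At least half of the vertices of $X$ have at most $2\delta|Z_1|$ neighbors in $Z_1$, and at least $(4/\varepsilon)^{j-1}z$ of these lie outside $Z_1$. Find $Z_2$ among the latter by induction. Then $Z=Z_1\cup Z_2$ satisfies
\[
 e(Z,Z)\le 2(2^{1-j}+2\delta)|Z_1|^2+4\delta|Z_1|^2=(2^{-j}+2\delta)|Z|^2. \qedhere
\]
\end{proof}

We also need a standard form of dependent random choice.

\begin{lem} \label{lem:drc}
Let $V,R$ be nonempty sets in $G$ with $e(V,R)\ge\delta|V||R|$, let $t$ be a positive integer, and let $\theta>0$. There is $K\in V^t$ such that $|\Gamma(K;R)|\ge\delta^t|R|/2$ and fewer than $4(\theta/\delta)^tN^D$ tuples $S\in\Gamma(K)^D$ satisfy $|\Gamma(S;V)|<\theta|V|$.
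\end{lem}
\begin{proof}
Choose $K$ uniformly. By convexity $\BBE|\Gamma(K;R)|\ge\delta^t|R|$, so the first property holds with probability at least $\delta^t/2$. A tuple $S$ with $|\Gamma(S;V)|<\theta|V|$ lies in $\Gamma(K)^D$ with probability at most $\theta^t$. By Markov's inequality, the second property fails with probability at most $\delta^t/4$.
\end{proof}

\subsection{Outline of proof}

We ignore constants and logarithmic factors in this outline. Lemma~\ref{lem:split} cuts $H$ into levels of rapidly decreasing size. Each level will be embedded greedily in a rich set, and all higher levels will be placed in a neighborhood $\Gamma(K)$ given by Lemma~\ref{lem:drc}. The part of $H$ that remains shrinks faster than these neighborhoods do. Eventually it fits into a core, of depth $a$ say.

For this to work, the proportion of $D$-tuples with few common neighbors in a rich set must be below $2^{-da}$. We can afford $t\approx\log(1/\theta)\approx E$ in Lemma~\ref{lem:drc}, so we need $E^2\ge da$. Vertices sent to the core have unbounded degree, and they may still leave a few lower neighbors with no room. We move those neighbors into the core as well.

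Ramsey's theorem provides a core with $a\approx dq$, which leads to $E\approx d\sqrt q$. To do better, we try to halve $a$ repeatedly. If some large set is $(2^{-d},2^{-a})$-rich in both colors, then it can take all vertices of degree up to about $2^a$ as a single level, and there is no need to reduce $a$ further. Otherwise we find $B$ small sets that are almost completely joined, in one color, to each other and to a set of depth about $Bd$. A clique can be assembled from $B$ pieces, one in each small set, and this reduces $a$ to $dq/B$. The conditions $E\ge Bd$ and $E^2\ge d\cdot dq/B$ balance at $E\approx dq^{1/3}$.

\section{Embedding scheme} \label{sec:embedding}

\begin{dfn}
A {\em ladder} in $G$ of {\em height} $\sigma$ and {\em tolerance} $\mu>0$ consists of real numbers $0=\sigma_1<\dots<\sigma_{J+1}=\sigma$, where $J\ge0$, sets $V(G)=Q_1\supseteq\dots\supseteq Q_{J+1}$ with $|Q_{J+1}|\ge\mu$, and for each $i\in[J]$ a set $V_i\subseteq Q_i$ and a number $\alpha_i>0$. With $n_i=2^{-\sigma_i}n$, we require the following for each $i\in[J]$.
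\begin{itemize}
\item[(L1)] $V_i$ is $\big(\alpha_i,\frac{\alpha_in_{i+1}}{32dn_i}\big)$-rich, and $\alpha_i|V_i|\ge20n_i$.
\item[(L2)] Fewer than $\mu^D$ tuples $S\in Q_{i+1}^D$ satisfy $|\Gamma(S;V_i)|<\alpha_i\delta^{-d}|V_i|$.
\end{itemize}
The sets $V_i$ are the {\em rungs} of the ladder, and $Q_{J+1}$ is its {\em top}.
\end{dfn}

\begin{thm} \label{thm:ladder}
Let $G$ have a ladder of height $\sigma$ and tolerance $\mu\le2^{-2(E+\sigma)}N$. If $2^\sigma>n$, or if the top of the ladder has clique depth at most $(E+\sigma)/16$, then $G$ is universal for $\mathcal H$.
\end{thm}

\subsection{Embedding into a core}

The following lemma adapts Lee's random embedding \cite{Lee} so that the set being embedded may grow during the process.

\begin{lem} \label{lem:top}
Let $H\in\mathcal H$, $1\le p\le n$ and $\Delta\ge d$. Let $P_0\subseteq V(H)$ be a closed set of size at most $p$, outside which all degrees are at most $\Delta$. Let $A_1,\dots,A_q$ be an $(m,\eta)$-core in $G$ with union $A$. For each $u\notin P_0$, let some tuples from $A$ be declared {\em safe for $u$}. Assume that the empty tuple is safe, and that for each safe tuple $S$ of length less than $D$, at most $\mu$ vertices $v\in A$ make $Sv$ unsafe. Suppose that
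\[
 m\ge\max\{500p,\,2^{10D}\},\qquad \sqrt\eta\le\min\Big\{\frac1\Delta,\,\frac p{20n}\Big\},\qquad \mu\le\frac{pm}{80dn}.
\]
Then there are a closed set $P\supseteq P_0$ with $|P|\le4p$, an ordering of $P$, and an embedding of $H[P]$ into $G[A]$ such that for every $u\notin P$, the images of its neighbors in $P$, taken in order, form a tuple that is safe for $u$.
\end{lem}
\begin{proof}
Fix a proper coloring of $H$ with colors in $[q]$. We embed vertices one at a time, in batches, using a degeneracy order within each batch. At any moment, $S(u)$ denotes the tuple of images of the embedded neighbors of $u$, in the order in which they were embedded.

The first batch is $P_0$. While the batch that completes $P_t$ is being embedded, a vertex $u\notin P_t$ becomes {\em spoiled} if $S(u)$ ceases to be safe for $u$. When the batch is finished, let $P_{t+1}$ be the closure of the set consisting of $P_0$ and all vertices spoiled so far. If $P_{t+1}=P_t$, we finish with $P=P_t$. Otherwise the next batch is $P_{t+1}\setminus P_t$. Since each $P_t$ is closed, $S(u)$ always has length less than $3d$ up to the turn of $u$.

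When the turn of a vertex $x$ of color $i$ comes, set
\[
 L(x)=\Gamma(S(x);A_i),\qquad X_x=\omega(S(x);A_i),\qquad \rho(x)=\max\{1,X_x\}.
\]
If the turn of $x$ never comes, set $X_x=0$. Note that $S(x)$ is a tuple from $A_{-i}$, so $X_x$ is finite and $|L(x)|\ge m/\rho(x)$. We abort if
\begin{itemize}
\item[(a)] the sum of $\rho$ over $x$ and all previously embedded vertices exceeds $m/100$, or
\item[(b)] more than half of $L(x)$ is already used.
\end{itemize}
Otherwise we map $x$ to a uniform unused vertex of $L(x)$. Thus, given the past, each vertex of $G$ is chosen with probability at most $2\rho(x)/m$.

\medskip
\noindent\textbf{Moments of the defect}. Fix $u\in V(H)$. If its turn comes, let $Y_u$ be the product of $\rho(x)$ over its previously embedded neighbors $x$. Otherwise let $Y_u=1$. We claim that for each tuple $S=(v_1,\dots,v_l)$,
\begin{equation} \label{eq:tuple}
 \BBE\big[\,Y_u^{-1}\,\mathbf 1\{\text{the turn of $u$ comes with }S(u)=S\}\big]\le(2/m)^l.
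\end{equation}
At any moment let $x_1,\dots,x_j$ be the embedded neighbors of $u$, in order. Put $\Phi=(2/m)^{l-j}/(\rho(x_1)\cdots\rho(x_j))$ if $j\le l$ and their images are $v_1,\dots,v_j$, and put $\Phi=0$ otherwise. By the bound on the conditional probabilities, $\Phi$ is a nonnegative supermartingale. Stopping it at the turn of $u$ gives \eqref{eq:tuple}.

Multiplying \eqref{eq:tuple} by the $2D$-th power of the defect of $S$ and summing, we obtain $\BBE[X_u^{2D}/Y_u]\le\eta$. The neighbors embedded before $u$ belong to a fixed set $F_u$ of size at most $\Delta$: for $u\in P_0$ take its earlier neighbors in the first batch, and otherwise take all its neighbors. Since $Y_u$ has at most $D$ factors, $Y_u\le1+\sum_{x\in F_u}X_x^D$. Let $M=\max_u\BBE[X_u^D]$, which is finite. The Cauchy--Schwarz inequality gives
\[
 \BBE[X_u^D]^2\le\BBE[X_u^{2D}/Y_u]\,\BBE[Y_u]\le\eta(1+\Delta M)\le\eta+\sqrt\eta\,M .
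\]
Hence $M^2\le\eta+\sqrt\eta M$, and so $M\le2\sqrt\eta\le p/(10n)$.

\medskip
\noindent\textbf{Ruling out (a)}. Nonzero defects exceed $1$, so $\BBE\sum_uX_u\le nM\le p/10$. Given the past, embedding $x$ spoils a given neighbor with probability at most $2\mu\rho(x)/m$. The expected number of spoiled vertices is therefore at most
\[
 \sum_x\deg(x)\,\frac{2\mu}m\,(1+M)\le\frac{8dn\mu}m\le\frac p{10}.
\]
By Markov's inequality, with probability at least $4/5$ we have $\sum_uX_u\le p$ and at most $p$ vertices are spoiled. In that case every $P_t$ has size at most $4p$ by \eqref{eq:closure}. The sum in (a) is then at most $5p\le m/100$, so (a) does not occur.

\medskip
\noindent\textbf{Ruling out (b)}. At most $m/100$ vertices are ever used, so (b) requires $X_x>0$. By the definition of a core, at most $m^D$ pairs $(i,S)$, with $S$ a tuple of length at most $D$ from $A_{-i}$, have nonzero defect. Each such defect is at most $\sqrt m$. Fix such a pair and let $L=\Gamma(S;A_i)$, so that $|L|\ge\sqrt m$.

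Let $\pi_j$ be the conditional probability that the $j$-th image lies in $L$. By (a) we always have $\sum_j\pi_j\le(2|L|/m)(m/100)=|L|/50$. If $I_j$ counts the images in $L$ among the first $j$, then $2^{I_j}e^{-\pi_1-\dots-\pi_j}$ is a supermartingale. So more than half of $L$ is used with probability at most $2^{-|L|/2}e^{|L|/50}\le e^{-\sqrt m/4}$. As $m\ge2^{10D}$, event (b) has probability at most $m^De^{-\sqrt m/4}<1/2$.

With positive probability, then, the process finishes with $|P|\le4p$. No vertex outside $P$ was spoiled, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ladder}}

Let $H\in\mathcal H$. Take the sets $U_i$ given by Lemma~\ref{lem:split} for the numbers $n_i$ of the ladder, and put $W_i=U_i\setminus U_{i+1}$. Write
\[
 \kappa=E+\sigma,\qquad p=n_{J+1}=2^{-\kappa}N,\qquad \Delta=8d2^\sigma .
\]
All degrees outside $U_{J+1}$ are at most $\Delta$. Also $\mu\le2^{-\kappa}p$, and hence $\Delta\mu\le p$.

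We use the bookkeeping of \cite{FS1} and \cite[Lemma 2.1]{DS}. For $i\in[J]$ and $l\le D$, call $S\in Q_{i+1}^l$ {\em $i$-safe} if fewer than $\mu^{D-l}$ of the tuples counted in (L2) begin with $S$. The empty tuple is $i$-safe. If $S$ is $i$-safe and $l<D$, then fewer than $\mu$ vertices $v\in Q_{i+1}$ make $Sv$ not $i$-safe, because each of them accounts for at least $\mu^{D-l-1}$ counted tuples. Moreover,
\begin{equation} \label{eq:safe}
 |\Gamma(S;V_i)|\ge\alpha_i\delta^{-d}|V_i|\qquad\text{for every $i$-safe }S,
\end{equation}
since otherwise all $|Q_{i+1}|^{D-l}\ge\mu^{D-l}$ extensions of $S$ would be counted.

If $p<1$, then $U_{J+1}$ is empty and we set $P=\emptyset$. Otherwise $2^\sigma\le n$, and Lemma~\ref{lem:core} with $b=\kappa/16$ gives an $(m,\eta)$-core in $Q_{J+1}$ with $m=2^{\kappa/2}p$ and $\sqrt\eta=2^{-d\kappa}$. Apply Lemma~\ref{lem:top} with $P_0=U_{J+1}$, declaring a tuple safe for $u\in W_i$ if it is $i$-safe. Its three numerical conditions follow from $p/n=2^{-\sigma}$ and $E\ge20D$. In both cases we have embedded a closed set $P\supseteq U_{J+1}$ with $|P|\le4p$.

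We now embed $W_i\setminus P$ into $V_i$ for $i=J,\dots,1$, using a degeneracy order within each level. For an unembedded vertex $u\in W_j$, let $S(u)$ list the images of its embedded neighbors in $P\cup U_{j+1}$, in order. As $P$ and $U_{j+1}$ are closed, $u$ has fewer than $D$ neighbors in their union. We keep $S(u)$ $j$-safe throughout.

While level $i$ is being embedded, let $L(u)$, for unembedded $u\in W_i$, be the set of vertices of $V_i$ adjacent to the images of all embedded neighbors of $u$. At the start of the level, \eqref{eq:safe} gives $|L(u)|\ge\alpha_i\delta^{-d}|V_i|$. We make sure that each earlier neighbor of $u$ in this level leaves at least a $\delta$ fraction of $L(u)$. Then $|L(u)|\ge\alpha_i|V_i|$ at all times.

To embed $x\in W_i\setminus P$, choose a vertex of $L(x)$ that avoids the following.
\begin{itemize}
\item The used vertices. There are at most $|P|+|U_i|\le5n_i\le\alpha_i|V_i|/4$ of them.
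\item For each unembedded neighbor $u\in W_i$ of $x$, the vertices with fewer than $\delta|L(u)|$ neighbors in $L(u)$. There are at most $8dn_i/n_{i+1}$ such $u$, so by (L1) this excludes at most $\alpha_i|V_i|/4$ vertices.
\item For each unembedded neighbor $u\in W_j$ of $x$ with $j<i$, the vertices $v$ for which $S(u)v$ is not $j$-safe. Since $V_i\subseteq Q_{j+1}$, this excludes at most $\Delta\mu\le n_i\le\alpha_i|V_i|/20$ vertices.
\end{itemize}
Fewer than $|L(x)|$ vertices are excluded, so a choice exists, and it preserves both invariants. This embeds $H$. \qed

\section{Proof of the main theorem} \label{sec:main}

Fix a coloring. We do not know in advance which color will provide the cliques for the top, so we build a ladder in each color. The next definition describes a set in which a top can be supplied whenever it is needed.

\begin{dfn}
Let $a\ge E$. A set $X$ is {\em $a$-prepared} if $n<2^{80a}$, or if the following holds. Whenever $K_\red$ and $K_\blue$ are tuples of at most $100a$ vertices of $X$ for which
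\begin{equation} \label{eq:reservoir}
 R=X\cap\Gamma_\red(K_\red)\cap\Gamma_\blue(K_\blue)
\end{equation}
has depth at most $a$, there is a color $c$ in which $\Gamma_c(K_c)$ has clique depth at most $5a$.
\end{dfn}

Put $T=10^7dh$. The following lemma is proved in Section~\ref{sec:prepare}.

\begin{lem} \label{lem:key}
Let $E\le a<w$, and suppose that $\dep(X)+10whT/a\le E/100$. Then $X$ has a subset of depth at most $\dep(X)+10whT/a$ that is either $a$-prepared or $(2^{-T},2^{-a})$-rich in both colors.
\end{lem}

\subsection{Extending ladders}

An {\em $a$-pair in $X$ of height $\sigma$} consists of a red ladder and a blue ladder, both of height $\sigma$ and tolerance $2^{-200a}N$, with the following properties. The top of the ladder of color $c$ is $\Gamma_c(K_c)$, where $K_c$ is a tuple of at most $\sigma$ vertices of $X$. The {\em reservoir} $R$ defined by \eqref{eq:reservoir} has depth at most $(E+\sigma)/100$.

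For $a\ge E$ and $\sigma\le99a$, the bound on the reservoir already ensures that the tops are larger than the tolerance. In particular, if $\dep(X)\le E/100$, then the two ladders without rungs form an $a$-pair in $X$ of height $0$.

\begin{lem} \label{lem:climb}
Let $a\ge E$ and let $X$ be $a$-prepared. If there is an $a$-pair in $X$ of height $\sigma_0\le a$ with $(E+\sigma_0)^2\ge C_0dh^3a$, then some color is universal for $\mathcal H$.
\end{lem}
\begin{proof}
Set
\[
 \lambda=\frac{E+\sigma_0}{1000h},\qquad t=\Big\lfloor\frac\lambda{400h}\Big\rfloor,\qquad \theta=2^{-\lambda},\qquad\alpha=\theta\delta^d,\qquad\varepsilon=2^{-4\lambda}.
\]
Then $10^9dh^2\le\lambda\le a$, so $\alpha\ge2^{-2\lambda}$ and $\alpha2^{-\lambda}/(32d)\ge\varepsilon$. Moreover $t(\lambda-h)\ge\lambda^2/(1600h)\ge1250da$, which gives
\begin{equation} \label{eq:tolerance}
 4(\theta/\delta)^tN^D\le(2^{-200a}N)^D.
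\end{equation}

We raise the height $\sigma$ of the pair in steps of $\lambda$ for as long as $\sigma<80a$ and $2^\sigma\le n$. Thus $\sigma\le81a$ throughout, and the tolerance is always small enough for Theorem~\ref{thm:ladder}. A step consists of two half-steps, first for red and then for blue. They act on a working set $R$, which is initially the reservoir. Each half-step will increase $\dep(R)$ by at most $\lambda/200$.

In the half-step for color $c$, let $z=\lfloor|R|/(2(4/\varepsilon)^h)\rfloor$. Since $N\ge2^{E+\sigma}$ and $5h\lambda\le(E+\sigma)/200$, we have
\[
 z\ge2^{-5h\lambda}|R|\ge2^{-(E+\sigma)/50}N\ge1/\delta.
\]
Apply Lemma~\ref{lem:rich}. If it gives a lopsided set, then by Lemma~\ref{lem:cliques}(ii) this set has clique depth at most $(E+\sigma)/50+1\le(E+\sigma)/16$ in some color. It lies in the tops of both ladders of height $\sigma$, so Theorem~\ref{thm:ladder} finishes the proof.

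Otherwise we obtain $V\subseteq R_0\subseteq R$ as in Lemma~\ref{lem:rich}(ii). Apply Lemma~\ref{lem:drc} to $V$ and $R_0$ in color $c$ to get $K\in V^t$. Add $V$ as a new rung, with parameter $\alpha$, to the ladder of color $c$, raise its height to $\sigma+\lambda$, and append $K$ to $K_c$. Condition (L1) holds by the choice of $\varepsilon$ and because
\[
 \alpha|V|\ge2^{-2\lambda-(E+\sigma)/50}N\ge20\cdot2^{-\sigma}n .
\]
Condition (L2) holds by \eqref{eq:tolerance}. Replace $R$ by $\Gamma_c(K;R)$, which increases its depth by at most $th+2\le\lambda/200$. As $t\le\lambda$, the two half-steps produce an $a$-pair in $X$ of height $\sigma+\lambda$.

If the process stops with $2^\sigma>n$, then Theorem~\ref{thm:ladder} applies at once. Otherwise $80a\le\sigma\le81a$ and $n\ge2^{80a}$. The reservoir has depth at most $a$, and $X$ is $a$-prepared. Hence the top of one of the ladders has clique depth at most $5a\le(E+\sigma)/16$ in its own color, and Theorem~\ref{thm:ladder} applies again.
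\end{proof}

\subsection{Graphs with few vertices}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Take $q=d+1$ and $E=\lceil C_0(dh^3+h^{3/2}\sqrt{d\log n})\rceil$, and let $a=E^2/(C_0dh^3)$. Then $a\ge\max\{E,\log n\}$, so $n<2^{80a}$ and the whole vertex set is $a$-prepared. Lemma~\ref{lem:climb} with $\sigma_0=0$ gives $r(H)\le2^En$. The last assertion follows since $r(H)\ge n$.
\end{proof}

\subsection{General graphs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take
\[
 E=\big\lceil C_0d\,(q^{1/3}h^{5/3}+h^3)\big\rceil,\qquad a_0=\frac{E^2}{C_0dh^3}\ge E.
\]
It suffices to find a universal color when $N=2^En$. Put $a_j=2^ja_0$, and let $j_0\ge0$ be least with $a_{j_0}\ge w$.

The whole vertex set is $a_{j_0}$-prepared. Indeed, if $a\ge w$ and $n\ge2^{80a}$, then a set of depth at most $a$ has at least $4^w$ vertices. By Lemma~\ref{lem:cliques}(i), it has clique depth at most $3a$ in some color.

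Starting from the whole vertex set, apply Lemma~\ref{lem:key} successively with $a=a_{j_0-1},\dots,a_0$, for as long as it returns a prepared set. The depth condition holds at every step, since
\[
 \sum_{j\ge0}\frac{10whT}{a_j}=\frac{20whT}{a_0}=\frac{6.4\cdot10^9\,C_0d^3qh^5}{E^2}\le\frac E{100}.
\]
If we reach an $a_0$-prepared set, then Lemma~\ref{lem:climb} with $\sigma_0=0$ finishes the proof.

Otherwise there are $a\ge a_0$, a $2a$-prepared set $X$, and a set $V\subseteq X$ with $\dep(V)\le E/100$ that is $(2^{-T},2^{-a})$-rich in both colors. We build a $2a$-pair in $X$ of height $a/2$ in which both ladders have $V$ as their only rung, with $\alpha_1=2^{-T}$. Condition (L1) holds because $a\ge E\ge C_0dh^3$ gives
\[
 2^{-T-a/2}/(32d)\ge2^{-a}\qquad\text{and}\qquad 2^{-T}|V|\ge20n .
\]

Let $R_0$ be the set of vertices of $V$ with at least $\delta|V|$ neighbors in $V$ in each color. By richness, $|R_0|\ge|V|/2$. Let $t=\lfloor a/(1000h)\rfloor$ and $\theta=2^{-T}\delta^{-d}$. Apply Lemma~\ref{lem:drc} in red to $V$ and $R_0$ to obtain $K_\red$. Then apply it in blue to $V$ and $\Gamma_\red(K_\red;R_0)$ to obtain $K_\blue$. We have $\theta/\delta\le2^{-T/2}$ and $tT/2\ge2500da$. Hence $4(\theta/\delta)^tN^D\le(2^{-400a}N)^D$, which gives (L2). Both tuples have length $t\le a/2$, and the reservoir has depth at most
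\[
 \frac E{100}+1+2(th+1)\le\frac{E+a/2}{100}.
\]
This is the required pair. Finally, $(E+a/2)^2\ge2aE\ge C_0dh^3\cdot2a$, so Lemma~\ref{lem:climb} applies with $2a$ in place of $a$.
\end{proof}

\section{Preparing the host graph} \label{sec:prepare}

It remains to prove Lemma~\ref{lem:key}. As in \cite{GRR1,CFS}, a failure of richness in one color gives a nearly complete pair in the other. We use these pairs to produce cliques that survive the later passage to $\Gamma_c(K_c)$.

\begin{proof}[Proof of Lemma~\ref{lem:key}]
We may assume that $n\ge2^{80a}$, as otherwise $X$ is $a$-prepared. In particular, every set of depth at most $4a$ has at least $1/\delta$ vertices.

Call a set {\em balanced} if it has depth at most $a$ and contains no lopsided set of depth at most $4a$. Take a maximal family of disjoint balanced subsets of $X$, and let $X_1$ be its union.

Suppose first that $|X_1|<|X|/2$. Every subset of $X\setminus X_1$ of depth at most $a$ contains a lopsided set of depth at most $4a$. By Lemma~\ref{lem:cliques}(ii), it has clique depth at most $5a$ in some color. Thus $X\setminus X_1$ is $a$-prepared, and its depth is at most $\dep(X)+1$.

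From now on let $|X_1|\ge|X|/2$, and put $B=\lceil wh/a\rceil\le2wh/a$. We construct $X_1\supseteq X_2\supseteq\dots\supseteq X_{2B}$ with $|X_{j+1}|\ge2^{-T-1}|X_j|$. All these sets then have depth at most
\[
 \dep(X)+2B(T+1)\le\dep(X)+10whT/a\le E/100 .
\]
If some $X_j$ is $(2^{-T},2^{-a})$-rich in both colors, we are done. Otherwise, given $X_j$, there are a color $c_j$ and sets $X',Y\subseteq X_j$ with $|X'|\ge2^{-T}|X_j|$ and $|Y|\ge2^{-a}|X_j|$, such that each vertex of $Y$ has fewer than $\delta|X'|$ neighbors in $X'$ in the color other than $c_j$.

The balanced sets of our family partition $X_1$, so one of them, say $F$, satisfies $|Y\cap F|\ge|F||Y|/N$. Put $Y_j=Y\cap F$. Then
\[
 \dep(Y_j)\le2a+E/100\le2.01a .
\]
Let $X_{j+1}$ consist of the vertices of $X'$ with at most $2\delta|Y_j|$ neighbors in $Y_j$ in the color other than $c_j$. It contains at least half of $X'$. Since $|Y_j|\ge1/\delta$,
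\begin{equation} \label{eq:complete}
 \text{each vertex of $X_{j+1}$ is joined in color $c_j$ to at least $(1-3\delta)|Y_j|$ vertices of $Y_j$.}
\end{equation}

We claim that $X_{2B}$ is $a$-prepared. Among the indices $1,\dots,2B-1$ there is a set $I$ of $B$ indices with the same color $c_j=c$. Let $K_c$ be any tuple of at most $100a$ vertices of $X_{2B}$. We build ordered cliques of color $c$ on $w$ vertices in $\Gamma_c(K_c)$, taking a fixed number $g_j\le\lceil w/B\rceil$ of vertices from $Y_j$ for each $j\in I$, where $\sum_{j\in I} g_j=w$. The indices are treated in decreasing order.

When we reach $Y_j$, the entries of $K_c$ and all vertices chosen so far lie in $X_{j+1}$. We have $3\delta(100a+w)\le303\delta w\le\frac12$. So by \eqref{eq:complete}, the common neighborhood $Z$ in $Y_j$ of all these vertices, in color $c$, has size at least $|Y_j|/2$.

As long as $\dep(Z)\le4a$, the set $Z$ is not lopsided, because it lies in a balanced set. Hence $e_c(Z,Z)>3\delta|Z|^2$, and at least $\delta|Z|$ vertices of $Z$ have at least $\delta|Z|$ neighbors of color $c$ in $Z$. Choose one of them, replace $Z$ by its neighborhood of color $c$ in $Z$, and repeat until $g_j$ vertices have been chosen. Every set $Z$ that occurs, and every set from which a vertex is chosen, has depth at most
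\[
 2.01a+1+h\lceil w/B\rceil\le3.01a+1+h\le4a .
\]
So the construction can always continue, and there are at least $2^{-4a}N$ choices for each of the $w$ vertices. Thus $\Gamma_c(K_c)$ has clique depth at most $4a$ in color $c$, which proves the claim.
\end{proof}

\section{Concluding remarks} \label{sec:remarks}

\noindent\textbf{Determining the constant}. The best constant $c_d$ in the Burr--Erd\H{o}s conjecture is now known to lie between $2^{\Omega(d)}$ and $2^{O(d^{4/3}\log^{5/3}d)}$. The exponent $4/3$ arises from two constraints in our proof. Lemma~\ref{lem:climb} needs $E^2\ge da$ and Lemma~\ref{lem:key} needs $Ea\ge d^2q$, both up to logarithmic factors. We have not been able to relax either of them by a power of $d$.

\medskip

\noindent\textbf{Small graphs}. Theorem~\ref{thm:small} leaves the conjecture of Conlon, Fox, and Sudakov open for $\log n<d\log^3d$. The full conjecture is equivalent to the statement that $d$-degenerate graphs on at most $2^d$ vertices have Ramsey number $2^{O(d)}$. This is a natural test case for the bound $2^{O(d)}n$.

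\medskip

\noindent\textbf{More colors}. Lemmas~\ref{lem:cliques}(ii) and~\ref{lem:key} use the fact that where one color is rare, the other is nearly complete. Our argument is therefore specific to two colors, whereas the bound of \cite{CL} extends to any fixed number of colors. It would be interesting to obtain a subquadratic exponent for three colors.

\end{document}
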